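\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\LQ}{\mathrm{LQ}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Let}{L_{\textup{\'et}}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\RRe}{\mathrm{Re}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cd}{cd}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
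\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{The Lichtenbaum--Quillen conjecture in finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lichtenbaum--Quillen conjecture, now a theorem, says that algebraic $K$-theory with finite coefficients satisfies \'etale descent in degrees at least $e-1$, where $e$ bounds the cohomological dimension of the residue fields. We prove that the same range holds, from degree $4$ on, for the unstable theories represented by the motivic classifying spaces of $\GL_r$, $\SL_r$ and $\Sp_{2r}$. The result applies to all smooth schemes over fields of characteristic zero and finite cohomological dimension. The range is independent of $r$ and is sharp in every rank $r\ge 2$. The proof is an EHP-type induction on motivic spheres, based on the $\mathbb{P}^1$-Freudenthal theorem and the affine Grassmannian.
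\end{abstract}

\maketitle

\section{Introduction}
In \cite{Thomason}, Thomason proved that algebraic $K$-theory with finite coefficients satisfies \'etale descent once the Bott element is inverted. The Lichtenbaum--Quillen conjecture asserts that no inversion is needed in high degrees, and it follows from the norm residue theorem of Voevodsky and Rost \cite{Voe11,RO}. Let $X$ be smooth over a field $k$ of characteristic zero, let $p$ be a prime, and put
$$
e(X)=\dim X+\cd_p(k).
$$
Then $K_n(X;\Z/p^\nu)$ injects into its \'etale version for $n\ge e(X)-2$ and agrees with it for $n\ge e(X)-1$. Thomason's theorem has since been extended to other motivic spectra \cite{ELSO,BEO}. These are all stable results.

In positive degrees, $K$-theory is the colimit of the theories represented by the motivic classifying spaces $B\GL_r$. If $X$ is affine, then $\pi_0B\GL_r(X)$ is the set of vector bundles of rank $r$. At the trivial bundle, $\pi_nB\GL_r(X)$ is Jardine's unstable Karoubi--Villamayor group $\pi_{n-1}\GL_r(X\times\Delta^\bullet)$ \cite{Jardine,AHW}. One can ask whether the conjecture holds before passing to the colimit. For a fixed $r$, stability theorems reach only finitely many degrees, and the remaining homotopy sheaves of $B\GL_r$ are almost entirely unknown. We show that the answer is yes.

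\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic zero and finite cohomological dimension, and let $X$ be a smooth $k$-scheme. Let $G$ be $\GL_r$, $\SL_r$ or $\Sp_{2r}$. At every base point, the map
$$
\pi_n(BG(X);\Z/p^\nu)\to\pi_n((\Let BG)(X);\Z/p^\nu)
$$
is injective for $n\ge\max(e(X)-2,3)$ and bijective for $n\ge\max(e(X)-1,4)$.

If $k=\C$, the same is true of the realization map to $\pi_n(\Map(X^\an,BG^\an);\Z/p^\nu)$.
\end{theorem}

The bound $e(X)-1$ cannot be lowered in any rank $r\ge2$; see Remark~\ref{rem:sharp}.

The closest earlier work concerns complex realization for special sources. Gant--Williams \cite{GW} compare the bigraded homotopy groups of Stiefel varieties with the classical ones in a stable range. Asok--Bachmann--Hopkins \cite{ABH:survey} have announced that every class in $\pi_n(S^m)$ is represented by a morphism of complex affine quadrics, and that algebraic and topological vector bundles agree on even cellular affine varieties. Their method rests on the Bachmann--Hopkins solution of the Wilson space hypothesis. Theorem~\ref{thm:main} says nothing about $\pi_0$, but it allows arbitrary smooth $X$ and fields that are not algebraically closed. Its proof does not use Wilson spaces.

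We deduce Theorem~\ref{thm:main} from the corresponding statement for spheres.

\begin{theorem}[Corollary~\ref{cor:spheres}]\label{thm:spheres}
Let $k$ and $X$ be as above and let $S=S^{d+q\alpha}$ with $2\le d\le q$. For $n\ge3$, the map $\pi_n(S(X);\Z/p^\nu)\to\pi_n((\Let S)(X);\Z/p^\nu)$ is
\begin{enumerate}[(i)]
\item injective if $n\ge e(X)-2+d-q$, and
\item bijective if $n\ge e(X)-1+d-q$.
\end{enumerate}
\end{theorem}

The proof stabilizes $S$ one circle at a time, keeping $d\le q$ throughout. We show that each suspension map has a fiber built from spheres of at least twice the weight, with a smaller value of $d-q$. Spaces of weight at least $e(X)$ satisfy descent, so we can argue by induction. For the simplicial circle the fibers are controlled by the James construction, as in \cite{WW}. For $\Gm$ they are controlled by Bachmann's description of $\Gm$-loop groups as affine Grassmannians \cite{Bac:Gr}. The Grassmannian of $\SL_2$ was used as a model for a $\Gm$-loop space of a sphere in \cite{ABH:Whitehead}.

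\subsection*{Outline}
Section~\ref{sec:prelim} collects the results we need from the literature and bounds the cells in the fibers of suspension maps. Section~\ref{sec:spheres} establishes a descent range for spectra and then carries out the induction that proves Theorem~\ref{thm:spheres}. Section~\ref{sec:proof} passes from spheres to classical groups and from the \'etale to the analytic topology.

\subsection*{Notation}
The following conventions remain in force below.
\begin{itemize}
\item $k$ has characteristic zero and $\sup_\ell\cd_\ell(k)<\infty$. Smooth schemes are of finite type over $k$, and $p$ is a fixed prime.
\item A \emph{motivic space} is an $\A^1$-invariant Nisnevich sheaf of spaces on smooth schemes. Schemes, colimits and classifying spaces are tacitly replaced by their motivic localizations. We write $Y(X)$ for the space of sections over $X$.
\item $\upi_n$ denotes a Nisnevich homotopy sheaf, and connectivity refers to these sheaves. A spectrum is \emph{$n$-connective} if its homotopy sheaves vanish below degree $n$.
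\item $S^{d+q\alpha}=S^d\wedge\Gm^{\wedge q}$ has \emph{dimension} $d$ and \emph{weight} $q$. We put $\pi_{d+q\alpha}=[S^{d+q\alpha},-]$ and write $\Omega^\alpha$ for $\Gm$-loops.
\item $\Sigma^\infty Y$ is the $S^1$-suspension spectrum, an object of $\SH^{S^1}_k$. The $\Gm$-stabilization adjunction is $\sigma^\infty:\SH_k^{S^1}\rightleftarrows\SH_k:\omega^\infty$, and $QY=\Omega^\infty\omega^\infty\sigma^\infty\Sigma^\infty Y$. The unit of either category is $\Sph$.
\item A spectrum is \emph{$q$-effective} if it lies in the localizing subcategory generated by the objects $\Gm^{\wedge q}\wedge X_+$. The slice tower and slices in $\SH_k$ are $f_q$ and $s_q$.
\item $M(E)=H\Z\wedge\sigma^\infty E$ is the motive of $E\in\SH_k^{S^1}$, and $M(Y)=M(\Sigma^\infty Y)$.
\item $\Let$ is \'etale hypersheafification.
\item $P^j=S^{j-1}\cup_pe^j$ and $\pi_j(-;\Z/p)=[P^j,-]$ for $j\ge2$, and similarly for $\Z/p^\nu$. This is a group for $j\ge3$ and a pointed set for $j=2$.
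\end{itemize}

\section{Preliminaries}\label{sec:prelim}
We use the following theorems of Morel \cite{Mor05,Mor12}.
\begin{enumerate}[(M1)]
\item If $Y$ is a connected pointed motivic space, then $\Omega^\alpha Y$ is connected and $\upi_n\Omega^\alpha Y$ is the contraction $(\upi_nY)_{-1}$. Hence $\pi_{n+q\alpha}Y=(\upi_nY)_{-q}(k)$. These formulas also hold for $S^1$-spectra.
\item If $Y$ is $(n-1)$-connected, then $\Sigma^\infty Y$ is $n$-connective. The smash product of an $m$-connective and an $n$-connective spectrum is $(m+n)$-connective.
\item If $Y$ is simply connected and $\Sigma^\infty Y$ is $n$-connective with $n\ge2$, then $Y$ is $(n-1)$-connected and $\upi_iY\cong\upi_i\Sigma^\infty Y$ for $i\le2n-2$.
\item For $d\ge2$ and $q\ge1$, the unit $S^{d+q\alpha}\to\Omega^\alpha S^{d+(q+1)\alpha}$ is an isomorphism on $\upi_d=\mathbf{K}_q^{MW}$.
\end{enumerate}
We also use the equivalence $\A^r\smallsetminus0\simeq S^{r-1+r\alpha}$ and the motivic fiber sequences \cite{Mor12,AHW}
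\begin{equation}\label{eq:stiefel}
\SL_{r-1}\to\SL_r\to\A^r\smallsetminus0\to B\SL_{r-1},\qquad
\Sp_{2r-2}\to\Sp_{2r}\to\A^{2r}\smallsetminus0.
\end{equation}
The groups in Theorem~\ref{thm:main} satisfy $G\simeq\Omega BG$, by the same references.

Write $O(d,q)$ for the weak cellular class of $S^{d+q\alpha}$, denoted $O(S^{d+q,q})$ in \cite[\S3]{ABH}. It contains $S^{d+q\alpha}\wedge X_+$ and is closed under colimits and cofiber extensions. It contains $O(d',q')$ when $d'\ge d$ and $q'\ge q$. Its members are $(d-1)$-connected and have $q$-effective suspension spectra.

\begin{theorem}[Asok--Bachmann--Hopkins]\label{thm:ABH}
Let $Y\in O(d,q)$ with $d,q\ge2$. Then
\begin{enumerate}[(i)]
\item $\Omega^\alpha Y\in O(d,q-1)$, and
\item the fiber of $Y\to QY$ lies in $O(d+1,2q)$.
\end{enumerate}
\end{theorem}

Part (i) is in \cite[Proposition 4.2.1]{ABH}. For a single $\mathbb{P}^1$-suspension, part (ii) is contained in \cite[Theorem 1]{ABH}. The statement for $Q$ follows by iteration, using \cite[Propositions 3.1.23 and 4.2.1]{ABH}.

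\begin{theorem}[Bachmann]\label{thm:Bachmann}\leavevmode
\begin{enumerate}[(i)]
\item Let $E\in\SH_k$ be effective and $n$-connective. Then $E\to H\Z\wedge E$ is surjective on $n$-th homotopy modules. If $H\Z\wedge E$ is $(n+1)$-connective, so is $E$.
\item $\Omega^\alpha\SL_r$ is equivalent to the affine Grassmannian $\mathrm{Gr}_{\SL_r}$, compatibly with the inclusions $\SL_r\subset\SL_{r+1}$. Its motive is that of the ind-variety $\mathrm{Gr}_{\SL_r}$. It is a direct sum with one summand $\Sigma^{i+i\alpha}H\Z$ for each Schubert cell of dimension $i$.
\end{enumerate}
\end{theorem}

Part (i) combines the Hurewicz theorem of \cite[\S3]{Bac:cons} with the inductive step in the proof of the conservativity theorem in \cite[\S4]{Bac:cons}. It uses $\cd_2(k)<\infty$. Part (ii) is proved in \cite{Bac:Gr}. We need (i) for $S^1$-spectra.

\begin{lemma}\label{lem:hurewicz}
Let $E\in\SH_k^{S^1}$ be bounded below and $2$-effective, and suppose that $M(E)$ is $n$-connective. Then $E$ is $n$-connective, and $\pi_{n+q\alpha}E\to\pi_{n+q\alpha}M(E)$ is surjective for $q\ge0$.
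\end{lemma}
\begin{proof}
Suppose that $E$ is $b$-connective. Let $E'\to E\to E''$ be its truncation for the $t$-structure generated by the objects $S^{b+2\alpha}\wedge X_+$. Then $E''$ is $b$-connective, and by (M1) so is $(\Omega^\alpha)^2E''$. By construction this last spectrum has no homotopy in degrees $\ge b$, so it vanishes. Thus $E''$ is both $2$-effective and right orthogonal to the $2$-effective spectra, whence $E''=0$. So $E$ is built from the $S^{b+2\alpha}\wedge X_+$ by colimits and extensions.

It follows that $E\to\omega^\infty\sigma^\infty E$ has $(b+1)$-connective fiber. Indeed, it is enough to check this on the generators, and after a shift we may take $b=3$. There it follows from (M3) and Theorem~\ref{thm:ABH}(ii). In particular $\upi_bE\cong\upi_b\omega^\infty\sigma^\infty E$. If $b<n$, this sheaf vanishes by Theorem~\ref{thm:Bachmann}(i). We may therefore take $b=n$, and surjectivity follows from (M1) and the same theorem.
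\end{proof}

Next we set up a way to count cells. Let
$$
\Gamma(d,q,c)=\{S^{d'+q'\alpha}\mid d'\ge d,\ q'\ge q,\ d'-q'\le c\}.
$$
Given a set $\Gamma$ of spheres, an \emph{$n$-approximation with cells in $\Gamma$} of $E\in\SH_k^{S^1}$ is a map $E'\to E$ with $n$-connective cofiber, where $E'$ is a finite iterated extension of members of $\Gamma$. We say that $E$ has \emph{type} $\Gamma$ if it has such an approximation for every $n$.

By (M1), every map from a $d$-dimensional sphere to a $(d+1)$-connective spectrum is null. So the cells of $E'$ can be attached in order of dimension, and those of dimension $\ge n$ can be discarded. Moreover, if $E_1\to E\to E_2$ is a cofiber sequence and $E_1,E_2$ have $n$-approximations with cells in $\Gamma$, then so does $E$. To see this, choose $E_2'$ with cells of dimension $<n$, lift $E_2'\to\Sigma E_1$ to $\Sigma E_1'$, and take the fiber.

For $q\ge2$ and $c\le0$, let $\cC(q,c)$ be the class of $2$-connected pointed motivic spaces $Y$ such that $\Sigma^\infty Y$ has type $\Gamma(3,q,c)$.

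\begin{lemma}\label{lem:fiber}
Let $W\to Y$ be a map of simply connected pointed motivic spaces, with fiber $F$, and put $C=\Sigma^\infty(Y/W)$.
\begin{enumerate}[(i)]
\item If $C$ is $n$-connective, then $\Sigma^\infty F$ is $(n-1)$-connective and $\upi_{n-1}\Sigma^\infty F\cong\upi_nC$.
\item If $\Sigma^\infty Y$ has type $\Gamma(2,0,0)$ and $C$ has type $\Gamma(4,q,c)$, with $q\ge2$ and $c\le0$, then $F\in\cC(q,c-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $A=\Sigma^\infty(\Omega Y)_+$ has a $1$-connective augmentation ideal $\bar A$. Since $Y$ is connected, $W$ and $Y$ are the homotopy orbits of $\Omega Y$ acting on $F$ and on a point. Hence the fiber $N$ of $\Sigma^\infty F_+\to\Sph$ is an $A$-module with underlying spectrum $\Sigma^\infty F$, and
$$
\Sph\otimes_AN\simeq\Sigma^{-1}C.
$$
For any $b$-connective $A$-module $N'$, the map $N'\to\Sph\otimes_AN'$ has the $(b+1)$-connective fiber $\bar A\otimes_AN'$. Thus a bounded below module $N'$ has the same connectivity and the same lowest homotopy sheaf as $\Sph\otimes_AN'$. This proves (i).

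Now let $E'\to\Sph\otimes_AN'$ be an $n$-approximation with cells of dimension $<n$, and let $V$ be the wedge of its lowest cells. By the previous paragraph, $V\to\Sph\otimes_AN'$ lifts to $N'$. Replace $N'$ by the cofiber of $A\wedge V\to N'$ and $E'$ by $E'/V$, and repeat. We obtain a map to $N'$, with $n$-connective cofiber, from a finite extension of modules $A\wedge S$, where $S$ runs over the cells of $E'$.

Apply this first to $\bar A$. Here $\Sph\otimes_A\bar A\simeq\Sigma^{-1}\Sigma^\infty Y$ has type $\Gamma(1,0,0)$. Suppose $A$ has an $n$-approximation with cells in $\Gamma(0,0,0)$, as it does for $n=0$. Then $A\wedge S$ has an $(n+1)$-approximation with such cells for each $S\in\Gamma(1,0,0)$. Hence so do $\bar A$ and $A\simeq\Sph\vee\bar A$. By induction, $A$ has type $\Gamma(0,0,0)$.

Applying the construction to $N$ now shows that $\Sigma^\infty F$ has type $\Gamma(3,q,c-1)$. By (M3), $\upi_2W\to\upi_2Y$ is an isomorphism, so $F$ is simply connected. A second use of (M3) shows that it is $2$-connected.
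\end{proof}

A \emph{finite complex} is a pointed motivic space obtained from a point by attaching finitely many cells $S^{d+q\alpha}$ in order of dimension.

\begin{lemma}\label{lem:finite}
Let $Y\in\cC(q,c)$ and $n\ge3$. There is a finite complex $W$ with cells in $\Gamma(3,q,c)$ and a map $W\to Y$ with $(n-2)$-connected fiber.
\end{lemma}
\begin{proof}
Suppose we have $W\to Y$, where the cells of $W$ have dimension $<d$, and an $n$-approximation $C'\to C=\Sigma^\infty(Y/W)$ with cells in $\Gamma(d,q,c)$. We begin with $W=*$ and $d=3$. For $d\le n$ the spectrum $C$ is $d$-connective. The fiber $F$ of $W\to Y$ is simply connected, so Lemma~\ref{lem:fiber}(i) and (M3) show that it is $(d-2)$-connected with $\upi_{d-1}F\cong\upi_dC$. If $d=n$ we are done.

Otherwise, by (M1), the $d$-dimensional cells of $C'$ come from maps $S^{d-1+q'\alpha}\to F$. Use these to attach cells to $W$ over $Y$. This replaces $C$ and $C'$ by their quotients by those cells, and raises $d$ by one.
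\end{proof}

For $S=S^{d+q\alpha}$ with $2\le d\le q$, define
$$
(S^+,JS)=\begin{cases}
(S^1\wedge S,\ \Omega S^+)&\text{if }d<q,\\
(\Gm\wedge S,\ \Omega^\alpha S^+)&\text{if }d=q.
\end{cases}
$$
The sphere $S^+$ again has dimension at most its weight. The next proposition contains the geometric input.

\begin{proposition}\label{prop:suspension}
The fiber of the unit $S\to JS$ lies in $\cC(2q,d-q-1)$.
\end{proposition}
\begin{proof}
Both spaces are simply connected. By Lemma~\ref{lem:fiber}(ii), it is enough to prove that $C=\Sigma^\infty(JS/S)$ has type $\{S^{id+iq\alpha}\mid i\ge2\}$. If $d<q$, this follows from the James splitting $\Sigma\Omega\Sigma S\simeq\bigvee_{i\ge1}\Sigma S^{\wedge i}$ \cite{WW,DH}.

Let $d=q$, so that $JS=\Omega^\alpha(\A^{q+1}\smallsetminus0)$. Put $G_r=\Omega^\alpha\SL_r$. The space $\Omega^\alpha B\SL_q$ is connected with loop group $G_q$, so applying $\Omega^\alpha$ to \eqref{eq:stiefel} gives
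\begin{equation}\label{eq:bar}
M(JS_+)\simeq M(G_{q+1\,+})\otimes_{M(G_{q\,+})}H\Z.
\end{equation}
The functor $\bigoplus_i\pi_{i+i\alpha}$ is a monoidal equivalence from the homotopy category of finite type sums of the modules $\Sigma^{i+i\alpha}H\Z$, $i\ge0$, to graded free abelian groups of finite type. By Theorem~\ref{thm:Bachmann}(ii), it takes $M(G_{r\,+})$ to a connected graded Hopf algebra $R_r$. As a graded group, $R_r$ consists of the Chow groups of $\mathrm{Gr}_{\SL_r}$. The Schubert paving and the Quillen--Garland--Raghunathan theorem \cite{Mitchell} identify these, compatibly in $r$, with $H_{2*}(\Omega SU(r))=\Z[b_1,\dots,b_{r-1}]$, where $b_i$ has degree $i$.

Thus $R_q/\ell\to R_{q+1}/\ell$ is an injection of connected Hopf algebras for every prime $\ell$, and the target is a free module over the source \cite[Theorem 4.4]{MM}. Therefore $R_{q+1}\otimes_{R_q}\F_\ell$ has Poincar\'e series $1/(1-t^q)$ for every $\ell$. So $R_{q+1}\otimes_{R_q}\Z$ is free, with one generator in each degree $iq$. Lifts of these generate the $R_q$-module $R_{q+1}$, and they form a basis by a count of ranks. Hence $M(G_{q+1\,+})$ is a free $M(G_{q\,+})$-module on these classes, and \eqref{eq:bar} gives
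$$
M(JS)\simeq\bigoplus_{i\ge1}\Sigma^{iq+iq\alpha}H\Z.
$$

The map $M(S)\to M(JS)$ is an integer multiple of the inclusion of the first summand. By (M3) and (M4) its cofiber is $(q+1)$-connective, so the integer is $\pm1$. Thus $M(C)$ is the sum of the terms with $i\ge2$. The spectrum $C$ is $2$-effective by Theorem~\ref{thm:ABH}(i). By Lemma~\ref{lem:hurewicz}, the lowest summand of $M(C)$ is realized by a map $S^{2q+2q\alpha}\to C$. Its cofiber is again $2$-effective, with motive the sum of the terms with $i\ge3$. Repeating this gives the required approximations.
\end{proof}

\section{Comparing motivic and \'etale spheres}\label{sec:spheres}
For a presheaf $Y$ of pointed spaces or spectra, let $D(Y)$ be the fiber of $Y\to\Let Y$. Put
$$
\delta_j(X,Y)=\pi_j(D(Y)(X);\Z/p)\qquad(j\ge2).
$$
We say that a pointed motivic space $Y$ \emph{satisfies $\LQ(w,b)$} if $\delta_j(X,Y)=*$ whenever $e(X)\le w$ and $j\ge\max(b,2)$. Equivalently, $\Map_*(P^{\max(b,2)},D(Y)(X))$ is contractible for these $X$.

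The functor $D$ commutes with finite limits, with $\Omega^\infty$, and with restriction to the small \'etale site of $X$. In particular, a fiber sequence $F\to W\to Y$ gives an exact sequence of pointed sets
\begin{equation}\label{eq:les}
\delta_j(X,F)\to\delta_j(X,W)\to\delta_j(X,Y)\to\delta_{j-1}(X,F),
\end{equation}
where the last term is present for $j\ge3$.

Our hypothesis on $k$ gives a uniform bound for the \'etale cohomological dimension of the \'etale $X$-schemes. This has two standard consequences \cite{Thomason,CM}. First, $E\mapsto D(E)(X)$ preserves colimits of presheaves of spectra. Second, if a Nisnevich sheaf $Y$ is $n$-connected on \'etale $X$-schemes, then $D(Y)(X)$ is $(n-n_X)$-connected, for a constant $n_X$ depending only on $X$.

\begin{lemma}\label{lem:formal}\leavevmode
\begin{enumerate}[(i)]
\item The property $\LQ(w,b)$ passes to retracts, to finite products, and from the fiber and base of a fiber sequence to its total space.
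\item If $Y$ satisfies $\LQ(w,b+1)$, then $\Omega Y$ satisfies $\LQ(w,b)$.
\item If $Y$ satisfies $\LQ(w+1,b)$, then $\Omega^\alpha Y$ satisfies $\LQ(w,b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only (iii) needs an argument. There is a fiber sequence
$$
\Omega^\alpha D(Y)\to\Omega^\alpha Y\to\Omega^\alpha\Let Y
$$
whose base is an \'etale hypersheaf. Hence $D(\Omega^\alpha Y)\simeq D(\Omega^\alpha D(Y))$. Let $j=\max(b,2)$. Since $e(X\times\Gm)=e(X)+1$, the presheaf $\Map_*(P^j,\Omega^\alpha D(Y))$ is contractible on all $X$ with $e(X)\le w$. This class of schemes is closed under passing to \'etale $X$-schemes, so the presheaf remains contractible there after applying $D$. Finally, $D$ commutes with $\Map_*(P^j,-)$.
\end{proof}

We start with spectra, following the slice arguments of Levine \cite{Lev14}; compare also \cite{BEO,GI}. We use three facts.

The first is the Beilinson--Lichtenbaum theorem \cite{Voe11}. It states that $\Z/p(i)\simeq\tau^{\le i}R\epsilon_*\mu_p^{\otimes i}$ for $i\ge0$, where $\epsilon$ maps the \'etale site to the Nisnevich site.

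The second is Levine's convergence theorem \cite{Lev13}. Let $E\in\SH_k$ be compact and fix $j$ and $t$. For all large $n$, the sheaf $\upi_j\omega^\infty f_nE$ vanishes on every finitely generated field of transcendence degree at most $t$ over $k$. Also, $f_n$ preserves connectivity.

The third describes slices. They are $H\Z$-modules \cite{Voe04,Pelaez}, and by \cite{Lev14,RSO}
\begin{equation}\label{eq:slices}
s_t\Sph\simeq\bigvee_{s\ge0}\Sigma^{t-s+t\alpha}H\Ext^{s,2t}_{MU_*MU}(MU_*,MU_*).
\end{equation}
This wedge is finite. The groups in it are finite for $s>0$, and are $\Z$ or $0$ for $s=0$.

For $E\in\SH_k$ we abbreviate $D(\omega^\infty E)$ to $D(E)$.

\begin{proposition}\label{prop:stable}
Let $X$ be smooth with $e(X)\le w$.
\begin{enumerate}[(i)]
\item If $E\in\SH_k$ is $w$-effective, then $D(E/p)(X)\simeq0$.
\item If $E=\Sigma^{d+q\alpha}\Sph$ with $q\ge0$, then $\pi_jD(E/p)(X)=0$ for $j\ge w-2+d-q$.
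\end{enumerate}
\end{proposition}
\begin{proof}
(i) First let $E=\Sigma^{w\alpha}H\Z\wedge Z_+$, with $Z$ smooth and projective of pure dimension $z$. By duality, $(E/p)(U)$ is a shift of $R\Gamma(U\times Z,\Z/p(w+z))$. Let $U$ be \'etale over $X$. The function fields of $U\times Z$ have $p$-cohomological dimension at most $w+z$, so $R^s\epsilon_*\mu_p^{\otimes(w+z)}$ vanishes on $U\times Z$ for $s>w+z$ \cite{BO}. By Beilinson--Lichtenbaum, $(E/p)(U)$ is then a shift of the \'etale cohomology of $U\times Z$. This is an \'etale hypersheaf in $U$, so $D(E/p)(X)\simeq0$.

By resolution of singularities and preservation of colimits, the same holds for $H\Z\wedge E'$ whenever $E'$ is $w$-effective. It therefore holds for every slice $s_iE'$ with $i\ge w$, since that slice is a retract of $H\Z\wedge s_iE'$.

For the general case we may take $E=\Sigma^{w\alpha}\sigma^\infty\Sigma^\infty Z_+$, which is compact and connective. We have just seen that $D(E/p)(X)\simeq D(f_nE/p)(X)$ for all $n\ge w$. Homotopy sheaves are unramified, so by Levine's theorem the connectivity of $\omega^\infty f_nE$ on \'etale $X$-schemes tends to infinity with $n$. Hence $D(E/p)(X)\simeq0$.

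(ii) By (i) we may replace $E$ by $E/f_wE$, and then by a slice $s_iE$ with $q\le i\le w-1$. By \eqref{eq:slices}, $s_iE/p$ is a finite sum of spectra $\Sigma^{n+i\alpha}H\F_p$ with $n\le i+d-q$. Here reduction modulo $p$ adds a suspension only to the terms with $s>0$. Beilinson--Lichtenbaum gives
$$
D(\Sigma^{n+i\alpha}H\F_p)\simeq(\tau^{>i}R\epsilon_*\mu_p^{\otimes i})[n+i-1].
$$
The sections of this complex have homotopy only in degrees at most $n-2\le w-3+d-q$.
\end{proof}

\begin{corollary}\label{cor:effective}
If $Y\in O(2,q)$ with $q\ge\max(w,2)$, then $Y$ satisfies $\LQ(w,2)$.
\end{corollary}
\begin{proof}
Let $F_0=Y$ and let $F_{i+1}$ be the fiber of $F_i\to QF_i$. Theorem~\ref{thm:ABH}(ii) gives $F_i\in O(2+i,q)$. Suppose $e(X)\le w$ and $j\ge2$. By Proposition~\ref{prop:stable}(i), $\delta_j(X,QF_i)=*$, so $\delta_j(X,F_{i+1})\to\delta_j(X,F_i)$ is surjective. For large $i$ these sets are trivial by connectivity.
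\end{proof}

We come to the induction. It has to treat spheres and more general spaces together.

\begin{theorem}\label{thm:induction}
For every $w\ge0$ the following hold.
\begin{enumerate}[(a)]
\item Every $Y\in\cC(q,c)$ satisfies $\LQ(w,w-1+c)$.
\item For $2\le d\le q$, the sphere $S^{d+q\alpha}$ satisfies $\LQ(w,w-2+d-q)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $(a_n)$ and $(b_n)$ for these statements restricted to $w\le q+n$, with all other parameters free. We prove $(a_0)$, and then $(a_{n-1})\Rightarrow(b_n)$ and $(a_{n-1}),(b_n)\Rightarrow(a_n)$ for $n\ge1$.

Fix $X$ and $j$. If $W\to Y$ has a sufficiently connected fiber, then so does $D(W)(X)\to D(Y)(X)$, and $\delta_j(X,W)\to\delta_j(X,Y)$ is surjective. By Lemma~\ref{lem:finite}, it is thus enough to prove each vanishing statement in (a) for finite complexes with cells in $\Gamma(3,q,c)$. These lie in $O(2,q)$, so $(a_0)$ follows from Corollary~\ref{cor:effective}.

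\emph{Proof of $(b_n)$.} Let $S=S^{d+q\alpha}$, $c=d-q$ and $w\le q+n$. Suppose first that $q\ge n$. The fiber of $S\to QS$ lies in $O(2,2q)$ and $w\le2q$, so it satisfies $\LQ(w,2)$. By Proposition~\ref{prop:stable}(ii), $QS$ satisfies $\LQ(w,w-2+c)$. Hence so does $S$.

Repeatedly replacing $S$ by $S^+$ leads to a sphere of weight at least $n$. So it remains to deduce $(b_n)$ for $S$ from $(b_n)$ for $S^+$. If $d<q$, then $S^+$ satisfies $\LQ(w,w-1+c)$. If $d=q$, then $w+1\le(q+1)+n$, and $S^+$ satisfies $\LQ(w+1,w-2)$. In either case, Lemma~\ref{lem:formal} shows that $JS$ satisfies $\LQ(w,w-2+c)$.

By Proposition~\ref{prop:suspension}, the fiber of $S\to JS$ lies in $\cC(2q,c-1)$. Since $w\le2q+n-1$, it satisfies $\LQ(w,w-2+c)$ by $(a_{n-1})$. Therefore $S$ does too.

\emph{Proof of $(a_n)$.} Fix $q$, an integer $w\le q+n$, and $X$ with $e(X)\le w$. We show by induction on $j\ge2$ that $\delta_j(X,Y)=*$ for all $c\le0$ with $j\ge w-1+c$ and all $Y\in\cC(q,c)$. As above, we may assume that $Y$ is a finite complex with cells in $\Gamma(3,q,c)$.

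If $j=2$, then $w\le3-c$. Every cell of $Y$ has weight at least $3-c$, so Corollary~\ref{cor:effective} applies.

Let $j\ge3$ and let $W\to Y$ be the inclusion of the $3$-dimensional cells. Then $W$ is a finite, possibly empty, wedge of spheres $S^{3+q_i\alpha}$ with $q_i\ge\max(q,3-c)$. Their product $\Pi$ satisfies $\LQ(w,w-1+c)$ by $(b_n)$. The spectrum $\Sigma^\infty(\Pi/W)$ is a wedge of smash products of two or more of these spheres. By Lemma~\ref{lem:fiber}(ii), the fiber of $W\to\Pi$ lies in $\cC(2q,c-1)$, so $(a_{n-1})$ applies to it. Hence $\delta_j(X,W)=*$.

By the same lemma, the fiber $F$ of $W\to Y$ lies in $\cC(q,c-1)$. Since $j-1\ge w-1+(c-1)$, the induction on $j$ gives $\delta_{j-1}(X,F)=*$. Now \eqref{eq:les} shows that $\delta_j(X,Y)=*$.
\end{proof}

The following lemma takes care of base points and of higher powers of $p$.

\begin{lemma}\label{lem:basepoints}
Let $Y\to Y'$ be a map of pointed Nisnevich sheaves, with $Y$ connected and with fiber $\Phi$. Let $j\ge2$, and suppose that $\Map_*(P^j,\Phi(U))$ is contractible for all $U$ \'etale over $X$. Then for $n\ge3$ and every base point $\xi\in Y(X)$, the map
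$$
\pi_n(Y(X);\Z/p^\nu)\to\pi_n(Y'(X);\Z/p^\nu)
$$
is injective if $n\ge j$ and bijective if $n\ge j+1$.
\end{lemma}
\begin{proof}
On \'etale $X$-schemes, let $\Phi_\xi$ be the fiber over the image of $\xi$, pointed by $\xi$. As $Y$ is connected, $\Phi_\xi$ is Nisnevich locally equivalent to $\Phi$. The sheaf $\Map_*(P^j,\Phi_\xi)$ is thus locally contractible, and hence contractible. This means that for $i\ge j$ the group $\pi_i\Phi_\xi(X)$ is $p$-divisible and $\pi_{i-1}\Phi_\xi(X)$ has no element of order $p$. So $\pi_i(\Phi_\xi(X);\Z/p^\nu)=*$ for $i\ge j$, and the long exact sequence gives the result.
\end{proof}

\begin{corollary}\label{cor:spheres}
Theorem~\ref{thm:spheres} holds, at every base point.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{thm:induction}(b), for $w=e(X)$, with Lemma~\ref{lem:basepoints}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
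The classical groups are assembled from spheres with $d-q=-1$, which is why the range does not depend on the rank.

\begin{proposition}\label{prop:groups}
The groups $\GL_r$, $\SL_r$ and $\Sp_{2r}$ satisfy $\LQ(w,w-3)$ for all $w$.
\end{proposition}
\begin{proof}
For $r\ge3$, the space $\A^r\smallsetminus0$ satisfies $\LQ(w,w-3)$ by Theorem~\ref{thm:induction}(b). The loop space $\Sp_2=\SL_2\simeq S^{1+2\alpha}$ is a retract of $\Omega\Sigma\SL_2\simeq\Omega S^{2+2\alpha}$. It therefore satisfies $\LQ(w,w-3)$, by the same theorem and Lemma~\ref{lem:formal}. Induction along \eqref{eq:stiefel} gives the result for $\SL_r$ and $\Sp_{2r}$. Finally, $\GL_r\cong\SL_r\times\Gm$ as pointed schemes, and $D(\Gm)\simeq*$ because $\Gm$ is an $\A^1$-invariant \'etale sheaf of sets.
\end{proof}

Now let $k=\C$. Complex realization $\RRe$ extends $X\mapsto X^\an$ and preserves colimits and finite products. It also inverts $\Let$-equivalences of presheaves \cite{DI}. So there is a natural map
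$$
\Let Y\to\Map((-)^\an,\RRe Y).
$$
Write $\Phi(Y)$ for its fiber.

A fiber sequence with connected base $Y$ is recovered from the action of $\Omega Y$ on the fiber by a bar construction. Hence $\RRe$ and $\Phi$ preserve such fiber sequences, and $\RRe Y\simeq B\,\RRe\,\Omega Y$. It follows that $\RRe$ preserves connectivity, and that it commutes with $\Omega^\infty$ on connective $S^1$-spectra.

\begin{proposition}\label{prop:betti}
Let $k=\C$, and let $Y$ be a member of $O(2,2)$ or one of the groups $\GL_r$, $\SL_r$, $\Sp_{2r}$. Then $\Map_*(P^2,\Phi(Y)(X))$ is contractible for every smooth $X$.
\end{proposition}
\begin{proof}
Let $Y\in O(2,2)$. The connectivity of $\Phi(F)(X)$ tends to infinity with that of $F$. The tower in the proof of Corollary~\ref{cor:effective} therefore reduces us to the spaces $\Omega^\infty A$, where $A=\omega^\infty E$ and $E\in\SH_\C$ is connective. For these it is enough to show that
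\begin{equation}\label{eq:artin}
\Let(A/p)(X)\to\mathrm{map}(X^\an_+,\RRe(A/p))
\end{equation}
is an equivalence of spectra.

Put $K=(A/p)(\C)$. The rigidity theorem \cite{HY,AD} says that $K\to(A/p)(\mathcal{O}^h_{U,x})$ is an equivalence for every closed point $x$ of a smooth variety $U$. Stalks at closed points detect isomorphisms of \'etale sheaves, so the map from the constant presheaf $K$ to $A/p$ is an $\Let$-equivalence. We may thus replace $A/p$ by $K$ on both sides of \eqref{eq:artin}. The homotopy groups of $K$ are killed by $p^2$. So Artin's comparison theorem identifies the $E_2$-pages of the two descent spectral sequences, and these converge because the cohomological dimensions are finite.

The groups are handled as in Proposition~\ref{prop:groups}. The fiber sequences used there have connected bases, and $\Phi(\Gm)(X)$ is discrete.
\end{proof}

\begin{corollary}[Theorem~\ref{thm:main}]
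Let $G$ be $\GL_r$, $\SL_r$ or $\Sp_{2r}$. At every base point, $BG(X)\to(\Let BG)(X)$ is injective on $\pi_n(-;\Z/p^\nu)$ for $n\ge\max(e(X)-2,3)$ and bijective for $n\ge\max(e(X)-1,4)$. If $k=\C$, so is $BG(X)\to\Map(X^\an,BG^\an)$.
\end{corollary}
\begin{proof}
Let $j=\max(e(X)-2,3)$. Since $j\ge3$ and $\Omega BG\simeq G$, we have
$$
\Map_*(P^j,D(BG))\simeq\Map_*(P^{j-1},D(G)).
$$
This is contractible on \'etale $X$-schemes by Proposition~\ref{prop:groups}, so Lemma~\ref{lem:basepoints} gives the first assertion.

If $k=\C$, the fiber of $BG\to\Map((-)^\an,BG^\an)$ is the total space of a fiber sequence with fiber $D(BG)$ and base $\Phi(BG)$. By Proposition~\ref{prop:betti}, $\Map_*(P^j,\Phi(BG))\simeq\Map_*(P^{j-1},\Phi(G))$ is contractible. Thus Lemma~\ref{lem:basepoints} applies again.
\end{proof}

\begin{remark}\label{rem:sharp}
The range of bijectivity is sharp for each of these groups that contains $\SL_2$. Let $k=\C$, let $p$ be odd, and let $X=\Gm^m$ with $m=3+i(p-1)$ and $i\ge1$. Iterating the Adams map gives a map $P^{2m-3}\to P^3$ that is an isomorphism on complex $K$-theory \cite{CN}. Composing with $P^3\to S^3\to G^\an$, we obtain a class in $\pi_{2m-2}(BG^\an;\Z/p)$ with nonzero image in $\pi_{2m-2}(BU;\Z/p)$. Pull it back along the collapse $X^\an\to S^m$ to $\pi_{m-2}(\Map(X^\an,BG^\an);\Z/p)$. Its image in topological $K$-theory is nonzero in the summand belonging to $\Gm^{\wedge m}$. The corresponding summand of $K_{m-2}(X;\Z/p)$ is $K_{-2}(\C;\Z/p)=0$. So realization is not surjective in degree $m-2=e(X)-2$. By Proposition~\ref{prop:betti}, the \'etale comparison map is not surjective in this degree either, once $m\ge6$.
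\end{remark}

\end{document}
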